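\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\MP}{MP}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bI}{\mathbb I}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
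\newcommand{\rest}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\title[The approachability ideal at all successors of regulars]{The approachability ideal at all successors of regular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from a supercompact cardinal with a measurable cardinal above it, we build a model of ZFC in which, for every uncountable regular cardinal $\mu$, the approachability ideal $I[\mu^+]$ contains no stationary set of ordinals of cofinality $\mu$. Mitchell obtained this for $\mu=\aleph_1$, answering a question of Shelah, and asked whether it can be done at several cardinals at once. Our model does it at all of them, including the successors of singular cardinals. It satisfies $2^\nu=\nu^{+3}$ for every infinite $\nu$, which is the least possible value.
\end{abstract}

\maketitle

\section{Introduction}

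Let $\mu$ be an uncountable regular cardinal and let $\vec a=\langle a_\alpha:\alpha<\mu^+\rangle$ be a sequence in $[\mu^+]^{<\mu}$. An ordinal $\gamma<\mu^+$ is \emph{approachable} with respect to $\vec a$ if it has a cofinal subset of order type $\cf(\gamma)$ whose proper initial segments all belong to $\{a_\alpha:\alpha<\gamma\}$. Shelah's ideal $I[\mu^+]$ consists of the sets $S\subseteq\mu^+$ such that, for some $\vec a$, all but nonstationarily many members of $S$ are approachable. Shelah proved the following in ZFC (see \cite{shelah91,shelah93}).
\begin{itemize}
\item The set of ordinals below $\mu^+$ of cofinality less than $\mu$ is in $I[\mu^+]$.
\item If $\lambda>\mu^+$ is regular, then the analogous ideal $I[\lambda]$ contains a stationary set of ordinals of cofinality $\mu$.
\item If $2^{<\mu}\le\mu^+$, then $I[\mu^+]$ also contains such a set.
\end{itemize}
He asked whether the arithmetic hypothesis in the last item is needed. Let $\MP(\mu)$, the \emph{Mitchell property} at $\mu$, be the statement
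\begin{center}
``no stationary set of ordinals of cofinality $\mu$ belongs to $I[\mu^+]$''.
\end{center}

Mitchell \cite{mitchell09} proved that $\MP(\aleph_1)$ is consistent. Other proofs were found by Gilton and Krueger \cite{gilton-krueger} and by Mohammadpour and Veli\v ckovi\'c \cite{mv}. All three use finite conditions with models as side conditions. In the last section of \cite{mitchell09}, Mitchell notes that his argument adapts to a single cardinal $\mu$ which is the successor of a regular cardinal, and asks whether it can be applied at several cardinals simultaneously.

More is known about the much weaker statement $\mu^+\notin I[\mu^+]$. Gitik and Krueger \cite{gitik-krueger} obtained it when $\mu$ is the successor of a singular cardinal. Unger \cite{unger21} obtained it for all $\mu^+$ in $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit. For global results on $I[\delta^+]$ with $\delta$ singular, a case that we do not treat, see Jakob and Poveda \cite{jakob-poveda}.

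We consider the global form of the questions of Shelah and Mitchell: does ZFC prove that $\MP(\mu)$ fails for at least one $\mu$? By the third item above, $\MP(\nu^+)$ implies $2^\nu\ge\nu^{+3}$. So a negative answer needs a model in which GCH fails at every cardinal, singular or regular. We construct such a model.

\begin{theorem}\label{main}
Assume that GCH holds, $\Omega$ is supercompact, and there is a measurable cardinal above $\Omega$. Then some generic extension $W$ of $V$ satisfies:
\begin{enumerate}
\item[(a)] $\Omega$ is inaccessible.
\item[(b)] $\MP(\mu)$ holds for every successor cardinal $\mu<\Omega$.
\item[(c)] $2^\nu=\nu^{+3}$ for every infinite cardinal $\nu<\Omega$.
\end{enumerate}
Consequently, if $\Omega'$ is the least inaccessible cardinal of $W$, then $W_{\Omega'}$ is a model of ZFC in which $\MP(\mu)$ holds for every uncountable regular $\mu$.
\end{theorem}

\begin{remark}
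In this model, for uncountable regular $\mu<\lambda$, the ideal $I[\lambda]$ contains a stationary set of ordinals of cofinality $\mu$ if and only if $\mu^+<\lambda$. Thus Shelah's theorem is sharp at every pair of cardinals. The assumption of GCH is harmless, since GCH can be forced while preserving the two large cardinals.
\end{remark}

The plan of the proof comes from Golshani's model for the tree property at all regular even cardinals \cite{golshani}. One prepares the universe with Mitchell forcings, and then uses Mitchell forcings again as the collapses interleaved in a Radin forcing. Radin forcing \cite{radin} with interleaved posets goes back to Foreman and Woodin \cite{foreman-woodin} and Cummings \cite{cummings92}. Two changes are needed for our problem.

First, the plan calls for a forcing for $\MP(\mu)$ which, like the forcing of \cite{mitchell72}, is a projection of a product of Cohen forcing and a closed forcing. As in \cite{mitchell09}, we shoot many clubs through sets of increasing Mahlo rank. In place of side conditions we use an Easton product of Cohen forcings below $\mu$.

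Second, in \cite{golshani} a successor point $\delta$ of the Radin club survives together with $\delta^+$. Since $\delta$ was inaccessible, $\delta^+\in I[\delta^+]$. Our interleaved forcings therefore reach beyond the next Radin point and collapse it. For this we use supercompact Radin forcing, and instead of building guiding generics we let each point carry a starting condition for the next collapse.

Section \ref{sec:pres} collects preservation lemmas. In Section \ref{sec:mitchell} we define our version of Mitchell's forcing, and in Section \ref{sec:prep} we use it to prepare the ground model. Section \ref{sec:radin} contains the Radin forcing and the proof of Theorem \ref{main}.

We write $p\le q$ when $p$ is stronger than $q$. A forcing is \emph{$\gamma$-closed} if decreasing sequences of length less than $\gamma$ have lower bounds. It is \emph{$\gamma$-distributive} if it adds no sequences of ordinals of length less than $\gamma$. We say that $\bD'$ \emph{absorbs} $\bD$ if the Boolean completion of $\bD$ embeds completely into that of $\bD'$.

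\section{Some preservation lemmas}\label{sec:pres}

The facts in the first lemma are standard. See \cite{cummings10} for (a) and (b), and \cite{unger13} for (c). Clause (d) is the usual consequence of mutual genericity.

\begin{lemma}\label{standard}
Let $\gamma$ be regular and uncountable.
\begin{enumerate}
\item[(a)] (Easton) A $\gamma$-closed forcing is $\gamma$-distributive in every $\gamma$-c.c.\ extension.
\item[(b)] (Laver) If $\bK$ forces that $\dot\bF$ is $\gamma$-closed, then there is a $\gamma$-closed forcing $\bF^*$ and a projection from $\bK\times\bF^*$ to $\bK*\dot\bF$ which is the identity on $\bK$.
\item[(c)] If $\bD\times\bD$ is $\gamma$-c.c., then $\bD$ adds no new subset of $\gamma$ all of whose proper initial segments are in $V$.
\item[(d)] If $V_1\subseteq V_2$ are models of ZFC and $g$ is generic over $V_2$ for a forcing in $V_1$, then every set of ordinals in $V_1[g]\cap V_2$ is in $V_1$.
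\end{enumerate}
\end{lemma}

The next lemma is essentially due to Gitik and Krueger \cite{gitik-krueger}. We include a proof.

\begin{lemma}\label{centered}
Suppose that $\MP(\mu)$ holds and $\bR$ is a union of fewer than $\mu$ centered sets. Then $\bR$ forces $\MP(\mu)$.
\end{lemma}

\begin{proof}
The forcing preserves cofinalities $\ge\mu$. Let $F_i$, for $i<\nu<\mu$, be filters covering the nonzero part of its Boolean completion. Let $\langle\dot a_\alpha:\alpha<\mu^+\rangle$ name a sequence in $[\mu^+]^{<\mu}$. For a name $\dot x$, let $\dot x[i]$ be the set of $\zeta$ such that, for some $\alpha<\mu^+$ and $\tau<\mu$,
\[
\|\,\zeta\in\dot x\ \wedge\ \dot x\cap\zeta=\dot a_\alpha\ \wedge\ \otp(\dot a_\alpha)=\tau\,\|\in F_i .
\]
Here $\tau$ is a strictly increasing function of $\zeta$, so $\otp(\dot x[i])\le\mu$. If $\alpha$ witnesses $\zeta\in\dot x[i]$, then $\dot x[i]\cap\zeta=\dot a_\alpha[i]$.

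Let $\vec b$ list the initial segments of size less than $\mu$ of the sets $\dot a_\alpha[i]$. Take a club $E$ such that, for $\gamma\in E$, the sets arising from $\alpha<\gamma$ are listed before $\gamma$, and $\gamma$ is not approachable with respect to $\vec b$ if $\cf(\gamma)=\mu$.

Suppose some condition forces that $\dot x$ witnesses the approachability, with respect to the $\dot a_\alpha$, of some $\gamma\in E$ of cofinality $\mu$. Then for some $i$ there are cofinally many $\zeta<\gamma$ in $\dot x[i]$ with a witness $\alpha<\gamma$. So $\dot x[i]\cap\gamma$ makes $\gamma$ approachable with respect to $\vec b$, a contradiction.
\end{proof}

\begin{definition}
Let $\theta<\mu$ be uncountable regular cardinals, with $\mu$ Mahlo, and let $J$ be a set. Then $\bA(\theta,\mu,J)$ consists of the partial functions $p:J\times\mu\to2$ such that
\[
|\dom(p)\cap(J\times\rho)|<\rho\quad\text{for every regular }\rho\in[\theta,\mu].
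\]
The order is reverse inclusion. We call the members of $J$ \emph{coordinates}.
\end{definition}

\begin{lemma}\label{easton}
The forcing $\bA(\theta,\mu,J)$ is $\theta$-directed closed and $\mu$-Knaster. If $\gamma\in(\theta,\mu)$ is Mahlo, it is the product of a $\gamma$-Knaster forcing and a $\gamma^+$-closed forcing.
\end{lemma}

\begin{proof}
Closure is clear. Given conditions $p_i$, $i<\mu$, identify the coordinates that they use with ordinals below $\mu$. For inaccessible $i>\theta$, the domain of $p_i\rest(i\times i)$ is bounded below $i$. By Fodor's lemma, $p_i\rest(i\times i)$ is constant on a stationary set. Thin this set so that $\dom(p_i)\subseteq i'\times i'$ whenever $i<i'$. The remaining conditions are pairwise compatible.

For the last assertion, split each condition into its parts on $J\times\gamma$ and on $J\times[\gamma,\mu)$. The first factor is $\bA(\theta,\gamma,J)$.
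\end{proof}

We use Mitchell's strongly generic conditions \cite{mitchell09}. Let $N\prec H(\chi)$ and let $\bL\in N$ be a forcing. A \emph{reduction} of $l\in\bL$ to $N$ is a condition in $\bL\cap N$ all of whose extensions in $N$ are compatible with $l$. A condition is \emph{strongly generic} for $N$ if each of its extensions has a reduction to $N$. Such a condition forces that $G_\bL\cap N$ is generic over $V$ for $\bL\cap N$. We call $\bL$ \emph{strongly proper for $N$} if every member of $\bL\cap N$ has a strongly generic extension.

\begin{definition}
Let $\mu$ be inaccessible.
\begin{enumerate}
\item[(a)] A \emph{$\mu$-model} is an $N\prec H(\chi)$ containing $\mu$ such that $\rho=N\cap\mu$ is an inaccessible cardinal below $\mu$, $|N|=\rho$, and ${}^{<\rho}N\subseteq N$.
\item[(b)] $\bL$ is \emph{$\mu$-strongly proper} if, for all large regular $\chi$, each member of $H(\chi)$ lies in a $\mu$-model for which $\bL$ is strongly proper.
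\item[(c)] $\bD$ is \emph{$\mu$-tame} if it is absorbed by some $\bE*\dot\bL$, where $\bE$ is $\mu$-distributive and forces that $\dot\bL$ is $\mu$-strongly proper.
\item[(d)] A forcing is \emph{$\mu$-small} if it is a finite product in which each factor is $\nu$-c.c.\ for some $\nu<\mu$, or is $\Col(\omega,{<}\mu)$, or has the form $\bA(\theta,\mu,J)$.
\end{enumerate}
\end{definition}

If $\mu$ is Mahlo, the trivial forcing is $\mu$-tame.

Suppose that $N$ is a $\mu$-model and $\bF\in N$ is $\mu$-closed. Below any member of $\bF\cap N$ we can build an \emph{$N$-generic sequence}, that is, a decreasing sequence $\vec f$ in $\bF\cap N$, of length $N\cap\mu$, which meets every dense open set in $N$. Let $\Delta\in N$ be a dense open subset of $\bL\times\bF$. By elementarity, the set of $l\in\bL\cap N$ such that $(l,f)\in\Delta$ for some $f$ in $\vec f$ is dense in $\bL\cap N$. Hence
\begin{equation}\label{meet}
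\text{if $G$ is generic over $V$ for $\bL\cap N$, then $G\times\ran(\vec f\,)$ meets $\Delta$.}
\end{equation}

\begin{lemma}\label{proper}
Let $\bL$ be $\mu$-strongly proper.
\begin{enumerate}
\item[(a)] If $\bL'$ is $\mu$-small, then its trivial condition is strongly generic for every $\mu$-model containing its parameters. So $\bL\times\bL'$ is $\mu$-strongly proper.
\item[(b)] If $\bF$ is $\mu$-closed or has size less than $\mu$, then $\bL$ is $\mu$-strongly proper in $V^\bF$.
\item[(c)] If $\bF$ is $\mu$-closed, then $\bF$ is $\mu$-distributive in $V^\bL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It is enough to treat one factor. In $\Col(\omega,{<}\mu)$ and in $\bA(\theta,\mu,J)$, the condition $p\cap N$ has size less than $N\cap\mu$. So it belongs to $N$, and it is a reduction of $p$. If $\bL'$ is $\nu$-c.c.\ with $\nu\in N\cap\mu$, then each maximal antichain of $\bL'\cap N$ belongs to $N$, and is therefore maximal in $\bL'$.

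(b) Given $f\in\bF$ and a name $\dot x$, take a $\mu$-model $N$ containing $\bF,f,\dot x$ for which $\bL$ is strongly proper. In the closed case, extend $f$ to a lower bound of an $N$-generic sequence. In the other case $\bF\subseteq N$. Either way we get a condition forcing that $N[G_\bF]$ is a $\mu$-model containing $\dot x$, and that $N[G_\bF]\cap V=N$. Strong properness of $\bL$ for $N$ depends only on $\bL\cap N$, and is absolute.

(c) Take a $\mu$-model $N$ for which $\bL$ is strongly proper, containing a given condition of $\bL\times\bF$ and a name for a sequence of ordinals of a fixed length less than $\mu$. Extend the first coordinate of the condition to be strongly generic, and the second to a lower bound of an $N$-generic sequence $\vec f$. By \eqref{meet}, the value of the name can then be computed from $G_\bL$ and $\vec f$.
\end{proof}

\begin{lemma}\label{tame}
Let $\bD$ be $\mu$-tame and let $\bF$ be $\mu$-closed.
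\begin{enumerate}
\item[(a)] Every set of fewer than $\mu$ ordinals in $V^\bD$ is covered by a set in $V$ of size less than $\mu$. In particular $\mu$ remains regular.
\item[(b)] If $\bL'$ is $\mu$-small, then $\bD\times\bF\times\bL'$ is $\mu$-tame.
\item[(c)] $\bF$ is $\mu$-distributive in $V^\bD$.
\item[(d)] $\bD$ remains $\mu$-tame after any forcing of size less than $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bE*\dot\bL$ witness tameness. For (a), work in $V^\bE$. A strongly generic condition for a suitable $N$ forces the given set into $N\cap\mathrm{Ord}$, and $N\cap\mathrm{Ord}\in V$.

In $V^\bE$, the forcing $\bF$ is still $\mu$-closed and $\bL'$ is still $\mu$-small. So $(\bE\times\bF)*(\dot\bL\times\bL')$ witnesses (b), by Lemma \ref{proper}(a),(b). Clause (c) follows from Lemmas \ref{proper}(c) and \ref{standard}(d).

For (d), let $|\bK|<\mu$. A $\bK$-name in $V^\bE$ for a sequence of ordinals of length less than $\mu$ can be taken to have size less than $\mu$, and then it lies in $V$. Thus $\bE$ is $\mu$-distributive in $V^\bK$, and Lemma \ref{proper}(b) applies.
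\end{proof}

\section{A version of Mitchell's forcing and its properties}\label{sec:mitchell}

Fix cardinals $\theta<\mu<\kappa<\lambda$, where $\theta$ is regular and uncountable, and $\mu,\kappa,\lambda$ are weakly compact. We define a forcing $\bM(\theta,\mu,\kappa,\lambda)$ which makes $\kappa=\mu^+$. It forces $\MP(\mu)$ when it is multiplied by a suitable forcing that makes $\lambda=\kappa^+$.

We begin by adding a substitute of length $\lambda$ for the Mahlo hierarchy. For $S\subseteq\kappa$, let $\Tr(S)$ be the set of regular $\delta<\kappa$ in which $S\cap\delta$ is stationary.

\begin{definition}
A condition in $\bH$ is a pair $h=(\gamma^h,\langle s^h_\eta:\eta\in z^h\rangle)$, where $\gamma^h<\kappa$, $z^h\in[\lambda]^{<\kappa}$, and each $s^h_\eta$ is a set of Mahlo cardinals in $(\mu,\gamma^h)$. We put $h'\le h$ iff
\begin{enumerate}
\item $\gamma^{h'}\ge\gamma^h$, $z^{h'}\supseteq z^h$, and $s^{h'}_\eta\cap\gamma^h=s^h_\eta$ for $\eta\in z^h$;
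\item $s^{h'}_\xi\setminus\gamma^h\subseteq s^{h'}_\eta\cap\Tr(s^{h'}_\eta)$ whenever $\eta<\xi$ are in $z^h$.
\end{enumerate}
\end{definition}

Taking unions shows that $\bH$ is $\kappa$-directed closed. Let $H$ be generic, and let $S_\eta$ be the union of the sets $s^h_\eta$ for $h\in H$.

\begin{lemma}\label{tower}
In $V[H]$, each $S_\eta$ is stationary in $\kappa$. If $\eta<\xi<\lambda$, then $S_\xi\setminus(S_\eta\cap\Tr(S_\eta))$ is bounded in $\kappa$.
\end{lemma}

\begin{proof}
The second assertion holds by density. For the first, let $\dot E$ name a club and let $h_0$ be a condition with $\eta\in z^{h_0}$. We build a continuous decreasing sequence $\langle h_i:i<\kappa\rangle$, and write $\gamma_i,z_i$ for its components.

At stage $i$, if $i>\mu$ is Mahlo and $\gamma_i=i$, first extend $h_i$ to height $i+1$ as follows. Put $i$ into $s_\xi$ for exactly those $\xi\in z_i$ such that $s^{h_i}_\zeta$ is stationary in $i$ for all $\zeta\in z_i\cap\xi$. This respects clause (2). Then, at every stage, extend to a condition $h_{i+1}$ which forces some ordinal in $(\gamma_i,\gamma_{i+1})$ into $\dot E$.

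Let $z=\bigcup_i z_i$, and for $\xi\in z$ let $s_\xi$ be the union of the sets $s_\xi^{h_i}$. We show by induction on $\xi$ that $s_\xi$ is stationary. Since $|z|\le\kappa$, the induction hypothesis and $\Pi^1_1$-indescribability give stationarily many Mahlo $i$ such that $s_\zeta\cap i$ is stationary for all $\zeta\in z_i\cap\xi$. Every such $i>\mu$ with $\gamma_i=i$ and $\xi\in z_i$ is in $s_\xi$.

Finally, if $i\in s_\eta$ and $\gamma_i=i$, then $h_{i+1}$ forces $i\in\dot E\cap\dot S_\eta$.
\end{proof}

Let $\bA=\bA(\theta,\mu,\lambda\times\kappa)$. For $p\in\bA$ and $J\subseteq\lambda\times\kappa$, let $p\rest J$ be the part of $p$ with coordinates in $J$. We abbreviate $p\rest(\{\eta\}\times\delta)$ to $p\rest(\eta,\delta)$.

We shall add sets $C_\eta\subseteq S_\eta$ by prescribing members and forbidding intervals, as in \cite{abraham-shelah,mitchell09}. The decision whether $\delta\in C_\eta$ is allowed to depend on the Cohen coordinates in $\{\eta\}\times\delta$.

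\begin{definition}
\begin{enumerate}
\item[(a)] A \emph{positive requirement} is a triple $(\eta,\delta,a)$, where $\eta<\lambda$, $\delta\in(\mu,\kappa)$ is Mahlo, $a\in\bA$, and $a=a\rest(\eta,\delta)$. It has \emph{height} $\delta$, and it \emph{accepts} the pair $(\eta,\delta)$ \emph{under} $a$.
\item[(b)] A \emph{negative requirement} is a triple $(\eta,[\alpha,\beta],b)$, where $\eta<\lambda$, $0<\alpha\le\beta<\kappa$, $b\in\bA$, and $b=b\rest(\eta,\beta)$. For each $\delta\in[\alpha,\beta]$, it \emph{rejects} $(\eta,\delta)$ \emph{under} $b\rest(\eta,\delta)$.
\item[(c)] A \emph{pre-term} is a set of requirements which has fewer than $\mu$ negative members, whose positive members have fewer than $\mu$ different heights, and which has at most $\delta$ positive members of each height $\delta$.
\item[(d)] A \emph{term} is a pre-term such that, whenever it accepts a pair under $a$ and rejects the same pair under $b$, the conditions $a$ and $b$ are incompatible.
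\end{enumerate}
\end{definition}

A pre-term \emph{mentions} the pairs that it accepts or rejects under some condition. If $G$ is $\bA$-generic, $q^G$ is the relation which gives value $1$ to the pairs that $q$ accepts under a member of $G$, and value $0$ to those that $q$ rejects under a member of $G$. If $q$ is a term, $q^G$ is a partial function from $\lambda\times\kappa$ to $2$.

For $p\in\bA$ we define a pre-term $q|p$. Replace each positive $(\eta,\delta,a)\in q$ by $(\eta,\delta,a\cup p\rest(\eta,\delta))$, deleting it if $a$ is incompatible with $p$. For each negative $(\eta,[\alpha,\beta],b)\in q$, let $\beta'\le\beta$ be largest such that $b\rest(\eta,\beta')$ is compatible with $p$. Replace the requirement by
\[
(\eta,\ [\alpha,\beta'],\ b\rest(\eta,\beta')\cup p\rest(\eta,\beta')),
\]
deleting it if $\beta'<\alpha$. Then $(q|p)^G\subseteq q^G$, with equality when $p\in G$.

\begin{lemma}\label{restrict}
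If $q$ is a term, $r$ is a pre-term, and $p$ forces that $q^{\dot G}\cup r^{\dot G}$ is a function, then $q\cup(r|p)$ is a term.
\end{lemma}

\begin{proof}
Otherwise some pair $(\eta,\delta)$ is accepted under $a$ and rejected under $b$, where $a,b$ are compatible and at least one of the two requirements is in $r|p$. Then $a\cup b$ extends $p\rest(\eta,\delta)$ and uses only coordinates in $\{\eta\}\times\delta$. So $a\cup b\cup p$ is a condition, and it forces that $q^{\dot G}\cup r^{\dot G}$ is not a function.
\end{proof}

\begin{definition}
In $V[H]$, let $\bT$ be the set of terms whose positive members $(\eta,\delta,a)$ all satisfy $\delta\in S_\eta$. In $V[H][G]$, let $\bQ=\{q^G:q\in\bT\}$. Both are ordered by reverse inclusion.

The forcing $\bM=\bM(\theta,\mu,\kappa,\lambda)$ consists of the triples $(h,p,q)$ such that $h\in\bH$, $p\in\bA$, $q$ is a term, and $\delta\in s^h_\eta$ for each positive $(\eta,\delta,a)\in q$. We put $(h',p',q')\le(h,p,q)$ iff $h'\le h$, $p'\le p$, and $p'\Vdash q'^{\dot G}\supseteq q^{\dot G}$.
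\end{definition}

Thus $\bM$ is a dense part of $\bH*(\bA*\dot\bQ)$. By Lemma \ref{restrict}, the map $q\mapsto q^G$ is a projection from $\bT$ to $\bQ$. This is the counterpart of Abraham's product analysis of Mitchell's forcing \cite{abraham}.

For $\delta<\kappa$ and $y\in[\lambda]^{<\kappa}\cap V$, let $\bT(\delta,y)$ be the set of members of $\bT$ which mention only pairs in $y\times\delta$. If $\delta>\mu$ is regular, each of these terms has size less than $\delta$. Call $(\delta,y)$ \emph{admissible} if $\delta>\mu$ is Mahlo and $|y|\le\delta$ in $V$, and $\delta\in S_\eta$ for all $\eta\in y$. In that case let
\[
m(\delta,y)=\{(\eta,\delta,\emptyset):\eta\in y\}\in\bT .
\]

\begin{lemma}\label{factor}
Let $(\delta,y)$ be admissible, and let $\bT'$ be the set of members of $\bT$ which mention no pair in $y\times(\delta+1)$. Below $m(\delta,y)$, the forcing $\bT$ is the product of $\bT(\delta,y)$, $\bT'$, and a factor whose requirements only accept pairs in $y\times\{\delta\}$.
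\end{lemma}

\begin{proof}
If $q\supseteq m(\delta,y)$ is a term and $(\eta,[\alpha,\beta],b)\in q$ with $\eta\in y$, then $\beta<\delta$ or $\alpha>\delta$. So $q$ splits into three parts of the stated kinds. Parts of different kinds mention disjoint sets of pairs, so they can be extended independently.
\end{proof}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $\bM\subseteq H(\lambda)$, and $\bM$ is $\theta$-directed closed.
\item[(b)] $\bM$ is $\gamma$-Knaster for every inaccessible $\gamma>\kappa$.
\item[(c)] $\bM$ is absorbed by $\bA\times(\bH*\dot\bT)$, and $\bH*\dot\bT$ is $\mu$-closed.
\item[(d)] $\bM$ is $\kappa$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given a directed set of size less than $\theta$, take the coordinatewise unions $h,p,r$. By Lemma \ref{restrict}, $(h,p,r|p)$ is a lower bound.

(b) A condition involves fewer than $\kappa$ indices $\eta<\lambda$. Given $\gamma$ conditions, thin them out so that these sets of indices form a $\Delta$-system, $\gamma^h$ is constant, and the conditions agree on the root. The coordinatewise union of any two is a common extension.

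(c) The union of an increasing sequence of fewer than $\mu$ terms is a term.

(d) Work in $V[H]$, where $\lambda$ is regular by (b). As $\bA$ is $\kappa$-small, it suffices to show that $\bT$ is $\kappa$-strongly proper. Take a continuous chain $\langle N_\delta:\delta<\kappa\rangle$ of elementary submodels of $H(\chi)$ of size less than $\kappa$, containing the given parameters, with $\mathcal P(N_\delta)\subseteq N_{\delta+1}$. Let $\xi<\lambda$ lie above $\lambda\cap\bigcup_\delta N_\delta$.

By Lemma \ref{tower} there is $\delta\in S_\xi$ such that $N_\delta\cap\kappa=\delta=|N_\delta|$, and $S_\xi\setminus S_\eta\subseteq\delta$ for all $\eta$ in $y=N_\delta\cap\lambda$. Then $N_\delta$ is a $\kappa$-model, $(\delta,y)$ is admissible, and $\bT\cap N_\delta=\bT(\delta,y)$. By Lemma \ref{factor}, $q\cup m(\delta,y)$ is strongly generic for every $q\in\bT\cap N_\delta$.
\end{proof}

Let $G_\bQ$ be $\bQ$-generic, and let $C_\eta$ be the set of $\delta$ such that $(\bigcup G_\bQ)(\eta,\delta)=1$.

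\begin{lemma}\label{clubs}
\begin{enumerate}
\item[(a)] $C_\eta$ is an unbounded subset of $S_\eta$. It contains each of its limit points $\delta<\kappa$ with $\cf^V(\delta)\ge\mu$.
\item[(b)] If $(\delta,y)$ is admissible and $\delta\in C_\eta$ for all $\eta\in y$, then $m(\delta,y)^G\in G_\bQ$.
\item[(c)] Every ordinal below $\kappa$ has cardinality at most $\mu$ in $V^\bM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unboundedness holds by density. Suppose that $\cf^V(\delta)\ge\mu$ and $q^G$ does not give $(\eta,\delta)$ the value $1$. Choose $\alpha\in(0,\delta)$ above all heights in $q$ that are less than $\delta$. By Lemma \ref{restrict}, $q^G$ has an extension in $\bQ$ which is $0$ on $\{\eta\}\times[\alpha,\delta]$. This density argument gives (a) and (b).

For (c), let $\rho\in(\mu,\kappa)$ be regular in $V$. Choose $\delta\in(\rho,\kappa)$ with $\cf^V(\delta)=\rho$ which is a limit point of $S_\eta$ for all $\eta<\mu$. As $\delta$ is singular, (a) shows that each $C_\eta$ is bounded in $\delta$. For any term there is an $\eta<\mu$ at which it has no negative requirement, and we may extend it to accept an arbitrarily large member of $S_\eta\cap\delta$. So $\langle\sup(C_\eta\cap\delta):\eta<\mu\rangle$ is unbounded in $\delta$. Thus no cardinal in $(\mu,\kappa)$ remains regular.
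\end{proof}

The next lemma is the branch lemma for $\bM$. Its proof splits conditions in the Cohen part, as in \cite{mitchell72}. The split has to be made at up to ${<}\mu$ coordinates at once, and this is the reason for using an Easton product.

\begin{lemma}\label{approx}
Let $\bD$ be $\mu$-tame, let $G_\bD\times(H*(G\times g))$ be generic for $\bD\times(\bH*(\bA\times\dot\bT))$, and let $G_\bQ$ be induced by $g$. Suppose that $(\gamma,y)$ is admissible and $m(\gamma,y)\in g$. Put $J=y\times\gamma$ and
\[
V_1=V[G_\bD][H][G\rest J][g\cap\bT(\gamma,y)].
\]
If $f:\mu\to\mathrm{Ord}$ is in $V[G_\bD][H][G][G_\bQ]$ and all its proper initial segments are in $V_1$, then $f\in V_1$.
\end{lemma}

\begin{proof}
Let $\bE*\dot\bL$ witness that $\bD$ is tame, and force further to extend $G_\bD$ to a generic $G_\bE*G_\bL$. Put
\[
V^*=V[G_\bE][H][g\cap\bT(\gamma,y)],\qquad V_2=V^*[G_\bL][G\rest J].
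\]
By Lemmas \ref{factor} and \ref{standard}(d), it is enough to show that $f\in V_2$.

Work in $V^*$. Here $\bL$ is $\mu$-strongly proper by Lemma \ref{proper}(b). No sequences of length less than $\mu$ have been added, so $\bA$ is $\mu$-small and the forcing $\bT'$ of Lemma \ref{factor} is $\mu$-closed. Write $\bA=\bA_0\times\bA_1$ and $G=G_0\times G_1$, where $\bA_0$ is the part on $J$.

Let $\bQ'=\{q^G:q\in\bT'\}$. By Lemma \ref{restrict}, $\bT'$ projects to $\bQ'$. The filter $G_\bQ$ is determined over $V^*$ by $G$ and the induced $\bQ'$-generic filter. So $f$ has an $\bL\times(\bA*\dot\bQ')$-name $\dot f$. We say that a triple in $\bL\times\bA\times\bT'$ forces a statement if its projection does. Assume for a contradiction that $(l,p,q)$ forces that $\dot f\notin V_2$, and that all proper initial segments of $\dot f$ are in $V_2$.

\begin{claim}\label{split}
For every $(l',p',q')\le(l,p,q)$ there are $l''\le l'$, $p^0,p^1\le p'$, $q^*\le q'$ and $i<\mu$ such that $p^0\rest J=p^1\rest J$, and the triples $(l'',p^0,q^*)$ and $(l'',p^1,q^*)$ force different values for $\dot f(i)$.
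\end{claim}

\begin{proof}
There are two extensions $(l'',\bar p^e,q^e)$ of $(l',p',q')$, for $e<2$, with $\bar p^0\rest J=\bar p^1\rest J$, which force different values for some $\dot f(i)$. Otherwise $\dot f$ could be computed from $G_\bL$ and $G_0$ below $(l',p',q')$.

Let $s$ be the set of $\eta$ at which $q^0$ or $q^1$ has a negative requirement. Then $|s|<\mu$. Let $\sigma(\eta)=(\eta,\gamma)$ for $\eta\in y$, and $\sigma(\eta)=(\eta,0)$ for $\eta\notin y$. Thus $\sigma(\eta)\notin J$, and $\sigma(\eta)\in\{\eta\}\times\delta$ whenever a member of $\bT'$ mentions $(\eta,\delta)$.

Choose $\tau<\mu$ with $\tau\ge|s|$ such that $\dom(\bar p^0)\cup\dom(\bar p^1)\subseteq(\lambda\times\kappa)\times\tau$. Let $c^e$ be the function with domain $\{(\sigma(\eta),\tau):\eta\in s\}$ and constant value $e$. Since $|s|\le\tau$, it belongs to $\bA$. Put
\[
p^e=\bar p^e\cup c^e,\qquad q^*=q'\cup(q^0|c^0)\cup(q^1|c^1).
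\]

We check that $q^*$ is a term. There is no conflict within $q'\cup(q^e|c^e)$, because $q'\subseteq q^e$. A conflict between $q^0|c^0$ and $q^1|c^1$ involves a negative requirement, so it occurs at some $\eta\in s$. But there the two conditions disagree at $(\sigma(\eta),\tau)$. Thus $q^*\in\bT'$.

Finally, $p^e$ forces $(q^*)^{\dot G}\supseteq(q^e)^{\dot G}$. So $(l'',p^e,q^*)$ forces everything that $(l'',\bar p^e,q^e)$ forces.
\end{proof}

Take a $\mu$-model $N$ containing all the objects of $V^*$ named above, for which $\bL$ is strongly proper, and let $\rho=N\cap\mu$. Let $\vec q$ be an $N$-generic sequence in $\bT'$ below $q$. Pass to a generic extension below $p$, a lower bound of $\vec q$, and a strongly generic extension of $l$. By \eqref{meet}, $f\rest\rho$ equals
\[
\{(i,\zeta): i<\rho,\ \text{some triple in }(G_\bL\cap N)\times(G\cap N)\times\ran(\vec q\,)\text{ forces }\dot f(i)=\zeta\}.
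\]
This describes an $(\bA_1\cap N)$-name in $V_2$, and $G_1\cap N$ is generic over $V_2$ for $\bA_1\cap N$. Since $f\rest\rho\in V_2$, some $p_1\in G_1\cap N$ forces over $V_2$ that the name equals $f\rest\rho$. We may assume that $p_1$ extends the $\bA_1$-part of $p$.

Consider the pairs $(l'',p_0)\in(\bL\times\bA_0)\cap N$ with the following property. There are $p_1^0,p_1^1\le p_1$ in $\bA_1\cap N$, a member $q^*$ of $\vec q$, and $i<\rho$, such that the triples $(l'',p_0\cup p^e_1,q^*)$ force different values for $\dot f(i)$. By Claim \ref{split}, elementarity, and the genericity of $\vec q$, these pairs are dense below $(l,p\rest J)$ in $(\bL\times\bA_0)\cap N$. So one of them lies in $G_\bL\times G_0$. Then $p^0_1$ and $p^1_1$ force over $V_2$ that our name takes different values at $i$. This contradicts the choice of $p_1$.
\end{proof}

\begin{theorem}\label{onelevel}
Let $\bD$ be a forcing such that:
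\begin{enumerate}
\item $\bD$ is $\mu$-tame;
\item for all large enough Mahlo $\gamma<\kappa$, $\bD$ is absorbed by the product of a $\gamma$-Knaster forcing and a $\gamma^+$-closed forcing;
\item $\bD$ forces $|\xi|\le\kappa$ for all $\xi<\lambda$;
\item in $V^{\bD\times\bM}$ the cardinals $\kappa,\lambda$ are regular, and every set of fewer than $\kappa$ ordinals is covered by a set in $V$ of size less than $\kappa$.
\end{enumerate}
Then $\bD\times\bM$ forces that $\mu$ is regular, $\kappa=\mu^+$, and $\MP(\mu)$ holds.
\end{theorem}

\begin{proof}
Work in $V[G_\bD][H][G][G_\bQ]$. By Lemmas \ref{tame} and \ref{basic}(c), $\mu$ is regular and all sets of fewer than $\mu$ ordinals lie in $V[G_\bD][G]$. By Lemma \ref{clubs}(c) and (4), $\kappa=\mu^+$.

Let $\vec a=\langle a_\alpha:\alpha<\kappa\rangle$ be a sequence in $[\kappa]^{<\mu}$. For each $\alpha$, fix an $\bA$-name in $V[G_\bD]$ for the increasing enumeration of $a_\alpha$. Choose conditions in $G$ deciding its length and each of its values, and let $J_\alpha$ be the set of coordinates that they use. Then $|J_\alpha|<\mu$, and $a_\alpha\in V[G_\bD][G\rest J]$ for every $J\supseteq J_\alpha$ in $V$. Fix $\xi<\lambda$ with $\bigcup_\alpha J_\alpha\subseteq\xi\times\kappa$.

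By (3) and (4), $V[G_\bD]$ contains an increasing sequence $\langle z_\alpha:\alpha<\kappa\rangle$ of members of $[\xi]^{<\kappa}\cap V$ with union $\xi$. Put $x_\gamma=\bigcup_{\alpha<\gamma}z_\alpha$. There is a club $E$ of ordinals $\gamma<\kappa$, all large enough for (2), such that:
\begin{enumerate}
\item[(i)] $J_\alpha\subseteq x_\gamma\times\gamma$ and $|z_\alpha|^V<\gamma$ for all $\alpha<\gamma$;
\item[(ii)] $\gamma$ is a limit point of $C_\eta$ for all $\eta\in x_\gamma\cup\{\xi+1\}$;
\item[(iii)] $S_{\xi+1}\setminus\Tr(S_\xi)$, and each set $S_\xi\setminus S_\eta$ for $\eta\in x_\gamma$, is a bounded subset of $\gamma$.
\end{enumerate}
Here $\Tr$ is computed in $V[H]$. Fix $\gamma\in E$ of cofinality $\mu$, and put $y=x_\gamma$. We show that $\gamma$ is not approachable with respect to $\vec a$.

By Lemma \ref{clubs}(a), $\gamma\in C_\eta$ for all $\eta\in y\cup\{\xi+1\}$. So in $V[H]$, the cardinal $\gamma$ is Mahlo and $S_\xi\cap\gamma$ is stationary. Let $\bD_0\times\bD_1$ absorb $\bD$ as in (2).

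We first show that $y\in V$. By Easton's lemma, $\langle z_\alpha:\alpha<\gamma\rangle\in V^{\bD_0}$. So $y$ is covered by a set $y'\in V$ of size $\gamma$. Enumerate $y'$ in $V$ in order type $\gamma$. Since $\gamma$ is regular in $V^{\bD_0}$, the trace of $y$ on a proper initial segment of the enumeration is the trace of a single $z_\alpha$, and hence is in $V$. By Lemma \ref{standard}(c), $y\in V$.

Thus $(\gamma,y)$ is admissible, and $m(\gamma,y)^G\in G_\bQ$ by Lemma \ref{clubs}(b). Force further to get a $\bT$-generic filter $g$ which contains $m(\gamma,y)$ and induces $G_\bQ$. Let $J$ and $V_1$ be as in Lemma \ref{approx}. By (i), $a_\alpha\in V_1$ for all $\alpha<\gamma$.

\begin{claim}
$\gamma$ is regular in $V_1$.
\end{claim}

\begin{proof}
The model $V'=V[G_\bD][H][G\rest J]$ is contained in an extension of $V$ by the $\gamma^+$-closed forcing $\bD_1\times\bH$, followed by the $\gamma$-c.c.\ forcing $\bD_0\times\bA$. So in $V'$, $\gamma$ is regular and $S_\xi\cap\gamma$ is stationary. It remains to force with $\bT(\gamma,y)$.

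In $V$, write $y$ as a continuous increasing union of sets $y_i$, $i<\gamma$, with $|y_i|\le|i|$. Each $\bT(i,y_i)$ has size less than $\gamma$. These sets have union $\bT(\gamma,y)$, and the union is continuous at inaccessible $i>\mu$.

Work in $V'$. Let $q\in\bT(\gamma,y)$, and let $\dot f$ name a function from some $\beta<\gamma$ into $\gamma$. Choose $N\prec H(\chi)$ containing all these objects, with $i=N\cap\gamma\in S_\xi$. By (iii) and elementarity, $(i,y_i)$ is admissible. Also $N\cap\bT(\gamma,y)=\bT(i,y_i)$. By Lemma \ref{factor}, $q\cup m(i,y_i)$ is strongly generic for $N$ in $\bT(\gamma,y)$. So it forces $\ran(\dot f)\subseteq i$.
\end{proof}

If $\gamma$ were approachable with respect to $\vec a$, there would be a cofinal function $f:\mu\to\gamma$ in $V[G_\bD][H][G][G_\bQ]$ with all proper initial segments in $V_1$. By Lemma \ref{approx}, $f\in V_1$. This contradicts the claim.
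\end{proof}

\section{The preparation}\label{sec:prep}

From now on we assume the hypotheses of Theorem \ref{main}. Let $Z$ consist of $\omega$ and the measurable cardinals $\delta\le\Omega$ of $V$. For $\delta\in Z$, let $\kappa_0(\delta)=\delta$, and let $\kappa_1(\delta)<\dots<\kappa_8(\delta)$ be the next eight weakly compact cardinals of $V$. They lie below the next measurable cardinal.

We define an Easton support iteration of length $\Omega+1$, with generic filter $G$ and initial segments $G_\delta$. Given $\delta\in Z$, write $\kappa_i=\kappa_i(\delta)$. If $\delta'\in Z$ is above $\delta$, also write $\kappa_9=\kappa_1(\delta')$ and $\kappa_{10}=\kappa_2(\delta')$. In $V[G_\delta]$, where $\kappa_1,\dots,\kappa_{10}$ are still weakly compact, let
\[
\bM_i=\bM(\kappa_{i-1}^+,\kappa_i,\kappa_{i+1},\kappa_{i+2})\qquad(1\le i\le8),
\]
\[
\bB(\delta)=\bM_1\times\dots\times\bM_6,\qquad \bI(\delta,\delta')=\bM_7\times\bM_8 .
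\]
For $\delta=\omega$ we add the factor $\Col(\omega,{<}\kappa_1)$ to $\bB(\delta)$.

The iteration forces with $\bB(\delta)$ at each $\delta\in Z$, and is trivial elsewhere. The posets $\bI(\delta,\delta')$ are not part of the iteration. They will be interleaved in the Radin forcing.

\begin{lemma}\label{local}
Let $\delta_0<\dots<\delta_n$ be in $Z$. Let $\mu_1<\dots<\mu_{8n+8}$ list the cardinals $\kappa_i(\delta_k)$ for $1\le i\le8$ and $k\le n$. Then $\prod_{k<n}\bI(\delta_k,\delta_{k+1})$ forces over $V[G]$ that:
\begin{enumerate}
\item[(a)] every $\mu_r$ is regular;
\item[(b)] for $r\le8n$, we have $\mu_{r+1}=\mu_r^+$, $2^{<\mu_r}<\mu_{r+3}$, and $\MP(\mu_r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k\le n$, and take $U=V[G_{\delta_k}]$ as the ground model. Use the notation $\kappa_i,\bM_i$ for $\delta=\delta_k$ and, if $k<n$, $\delta'=\delta_{k+1}$. Let $\Pi\in U$ be the product of $\bB(\delta_k)$ and those $\bI(\delta_l,\delta_{l+1})$ with $l\le k$.

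The later stages of the iteration, and the posets $\bI(\delta_l,\delta_{l+1})$ with $l>k$, are $\kappa_8^+$-closed in the models where they are defined. By Lemma \ref{standard}(b), the whole forcing over $U$ is absorbed by $\Pi\times\bF$ for some $\kappa_8^+$-closed $\bF$.

Let $\mu=\mu_r=\kappa_i$, where $1\le i\le 8$. The factors of $\Pi$ fall into four kinds, some of which may be absent.
\begin{itemize}
\item The factors $\bM_{i'}$ with $i'>i$ are $\mu$-closed.
\item The factor $\bM_i$ is absorbed by the product of a $\mu$-small forcing and a $\mu$-closed forcing, by Lemma \ref{basic}(c).
\item The factor whose third parameter is $\mu$ is $\mu$-tame, by Lemma \ref{basic}(d). If $i=1$ it was defined in $V[G_{\delta_{k-1}}]$, and we also use Lemma \ref{tame}(d).
\item Every other factor is $\mu$-small. Indeed, it is $\Col(\omega,{<}\mu)$, or it has size less than $\mu$, or its last parameter is $\mu$. In the last case it is $\gamma$-Knaster for all large inaccessible $\gamma<\mu$, by Lemma \ref{basic}(b), and this property survives forcing of size less than $\gamma$.
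\end{itemize}
By Lemma \ref{tame}(b), every subproduct of $\Pi\times\bF$ is $\mu$-tame. This gives (a), and shows that sets of fewer than $\mu$ ordinals are covered by such sets in $U$.

Now let $k<n$. By Lemma \ref{tame}(c), all bounded subsets of $\mu$ are added by the factors of the last three kinds. Their product has size $\mu_{r+2}$, and $\mu_{r+3}$ is inaccessible in $U$. So $2^{<\mu}<\mu_{r+3}$.

For the rest of (b), we apply Theorem \ref{onelevel} in $U$ to $\bM_i$. If $i\le6$, let $\bD$ be the product of the other factors of $\Pi$. This suffices, because $\Pi$ is $\kappa_8$-tame, and so $\bF$ adds no subsets of $\kappa_7$ to $U^\Pi$. If $i$ is $7$ or $8$, none of the other posets depends on the generic for $\bM_i$. Then the whole forcing has the form $\bD\times\bM_i$, where $\bD$ is absorbed by the product of $\bF$ and the other factors of $\Pi$.

Hypothesis (1) has been checked. Hypothesis (3) follows from Lemma \ref{clubs}(c), applied to $\bM_{i+1}$ if $i\le7$, and to the first factor of $\bB(\delta_{k+1})$ if $i=8$. Hypothesis (4) follows from (a) and the covering property above. For $i=8$ we use that property over $V[G_{\delta_{k+1}}]$, which is an extension of $U$ by a forcing $\bK$ of size less than $\kappa_9$.

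For (2), let $\gamma<\kappa_{i+1}$ be a large enough Mahlo cardinal. The factors of the last two kinds are $\gamma$-Knaster. Suppose first that $i\le7$. Then $\bM_{i+1}$ is absorbed by a product of the required form, by Lemmas \ref{basic}(c) and \ref{easton}. The later factors and $\bF$ are $\gamma^+$-closed, so (2) holds.

Suppose that $i=8$. The same argument in $V[G_{\delta_{k+1}}]$ shows that the stages from $\delta_{k+1}$ on, together with the $\bI(\delta_l,\delta_{l+1})$ for $l>k$, are absorbed there by a product $\bD_0\times\bD_1$ of the required form. Since $|\bK|<\gamma$, the forcing $\bK*\dot\bD_0$ is $\gamma$-Knaster. Lemma \ref{standard}(b) replaces $\dot\bD_1$ by a $\gamma^+$-closed forcing in $U$. So (2) holds in this case too.
\end{proof}

\begin{lemma}\label{dist}
In $V[G]$, for each $\delta\in Z$, the cardinal $\kappa_6(\delta)$ is regular and $2^{\kappa_2(\delta)}<\kappa_6(\delta)$. Moreover, each $\bI(\delta,\delta')$ is $\kappa_6(\delta)$-distributive.
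\end{lemma}

\begin{proof}
Use the first part of the preceding proof with $n=0$. All subsets of $\kappa_2$ are added to $V[G_\delta]$ by the factors of $\bB(\delta)$ up to $\bM_3$, whose product has size $\kappa_5$. The forcing from $V[G_\delta]$ to $V[G]$ is $\kappa_6$-tame, and $\bI(\delta,\delta')$ is $\kappa_6$-closed in $V[G_\delta]$. Now apply Lemma \ref{tame}(c).
\end{proof}

From now on $\bI(\delta,\delta')$ carries its separative preorder, in which $p\le q$ iff $p$ forces $q$ into the generic filter. This does not change the generic extensions. It ensures that, in $V[G]$, any intersection of fewer than $\kappa_6(\delta)$ dense open subsets is dense.

Let $\chi=\kappa_8(\Omega)^{++}$, and let $j$ be the ultrapower embedding of $V$ by a normal measure on $\mathcal P_\Omega(\chi)$. For $\delta>\omega$, the forcing $\bB(\delta)$ is $\delta^+$-directed closed and has size $\kappa_8(\delta)$. Since GCH holds, Silver's master condition argument (see \cite{cummings10}) lifts $j$, inside $V[G]$, to
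\[
j:V[G]\to M,\qquad\text{with }\ j(\Omega)>\chi,\quad {}^\chi M\subseteq M,\quad j(G)_{\Omega+1}=G .
\]
In particular $\Omega\in j(Z)$, and $M$ agrees with $V[G]$ on the cardinals $\kappa_i(\delta)$ and the posets $\bI(\delta,\delta')$ for $\delta,\delta'\le\Omega$.

\section{The Mitchell property at all regular cardinals}\label{sec:radin}

We work in $V[G]$. Subsections \ref{ss:measure}--\ref{ss:basic} develop the Radin forcing. Subsection \ref{ss:final} defines the model $W$, and Subsection \ref{ss:complete} verifies its properties.

\subsection{Measure sequences}\label{ss:measure}

For $\delta\in Z\setminus\{\omega\}$, let
\[
X_\delta=H(\kappa_2(\delta))^{V[G_\delta]}.
\]
This set has size $\kappa_2(\delta)$, and it includes $\bI(\delta',\delta)$ for all $\delta'\in Z\cap\delta$. In $V[G]$, the cardinal $\delta$ is inaccessible, and $X_\delta$ includes $H(\delta)$ and is closed under sequences of length less than $\delta$. We regard $X_\delta$ as a structure with $\in$, a constant for $\delta$, and the predicate
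\[
\{(\delta',g,h):\delta'\in Z\cap\delta,\ g\le h\text{ in }\bI(\delta',\delta)\}.
\]
An \emph{embedding} is an elementary map $e:X_{\delta'}\to X_\delta$ with critical point $\delta'$. It fixes $H(\delta')$ pointwise.

A \emph{tag at $\delta$} is a triple $t=(\delta',e,h)$, where $\delta'\in Z\cap\delta$, $h\in\bI(\delta',\delta)$, and $e:X_{\delta'}\to X_\delta$ is an embedding. If $\delta'=\omega$ we take $e=\emptyset$ instead. We say that $t$ \emph{starts at} $\delta'$. We put $(\delta',e,g)\le(\delta',e,h)$ iff $g\le h$.

Points and measure sequences are defined together, by recursion on $\delta$.

\begin{definition}
A \emph{point at $\delta$} is a pair $v=(t_v,w_v)$, where $t_v=(\delta_v,e_v,r_v)$ is a tag at $\delta$ with $\delta_v>\omega$, and $w_v$ is a measure sequence on $\delta_v$. Let $\Pt(\delta)$ be the set of points at $\delta$.

A \emph{measure sequence on $\delta$} is a pair $w=(\delta,\langle U_\alpha:\alpha<\ell\rangle)$, where $\ell<\kappa_6(\delta)$ and each $U_\alpha$ is a $\delta$-complete ultrafilter on $\Pt(\delta)$ with the following properties.
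\begin{enumerate}
\item[(M1)] For $x\in X_\delta$, the set $\{v:x\in\ran(e_v)\}$ is in $U_\alpha$. If $F(v)\in\ran(e_v)$ for $U_\alpha$-almost all $v$, then $F$ is constant on a set in $U_\alpha$.
\item[(M2)] If $D(v)$ is a dense open subset of $\bI(\delta_v,\delta)$ which depends only on $(e_v,w_v)$, then $\{v:r_v\in D(v)\}\in U_\alpha$.
\item[(M3)] A set $Y\subseteq\Pt(\delta)$ is in $U_\beta$ for all $\beta<\alpha$ iff $\{v:e_v^{-1}[Y]\in\cF(w_v)\}\in U_\alpha$.
\end{enumerate}
Here $\cF(w)$ is the family of subsets of $\Pt(\delta)$ which belong to every $U_\alpha$. We call $\ell$ the \emph{length} of $w$. If $\ell=0$, then $\emptyset\in\cF(w)$.
\end{definition}

Tags and points at $\delta$ belong to $X_\delta$. An embedding $f$ sends a tag $(\delta',e,h)$ to $(\delta',f\circ e,f(h))$, and a point $(t,w)$ to $(f(t),w)$. Moreover, $x$ is a tag, or a point, iff $f(x)$ is.

By (M1), each $U_\alpha$ is closed under diagonal intersections: if $Y_x\in U_\alpha$ for all $x\in X_\delta$, then $\{v:v\in Y_x\text{ for all }x\in\ran(e_v)\}\in U_\alpha$. Clause (M2) takes the place of a guiding generic.

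\begin{lemma}\label{exist}
There are a measure sequence $u$ on $\Omega$ of positive length, and a tag $t^*=(\Omega,j\rest X_\Omega,r)$ at $j(\Omega)$ in $M$, such that $(t^*,u)\in j(A)$ for all $A\in\cF(u)$.
\end{lemma}

\begin{proof}
By its closure, $M$ contains $j\rest X_\Omega$ and has the same measure sequences on $\Omega$ as $V[G]$. We define $U_\alpha$ for $\alpha<\kappa_6(\Omega)$ by recursion, so that each $u_\alpha=(\Omega,\langle U_\beta:\beta<\alpha\rangle)$ is a measure sequence.

There are at most $2^{\kappa_2(\Omega)}<\kappa_6(\Omega)$ functions $D$ as in (M2). The family of sets $j(D)(j\rest X_\Omega,u_\alpha)$ belongs to $M$. By Lemma \ref{dist} in $M$, there is a condition $r_\alpha\in j(\bI)(\Omega,j(\Omega))$ lying in all of them. Put
\[
v_\alpha=((\Omega,j\rest X_\Omega,r_\alpha),u_\alpha),\qquad U_\alpha=\{Y\subseteq\Pt(\Omega):v_\alpha\in j(Y)\}.
\]
Then $U_\alpha$ is $\Omega$-complete, and (M1) holds because $\ran(e_{v_\alpha})=j[X_\Omega]$. Clause (M2) holds by the choice of $r_\alpha$. Clause (M3) holds because $(j\rest X_\Omega)^{-1}[j(Y)]=Y$.

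The families $\cF(u_\alpha)$ decrease, and they are subsets of a set of size less than $\kappa_6(\Omega)$. So $\cF(u_\alpha)\subseteq U_\alpha$ for some $\alpha$, necessarily positive. Let $(t^*,u)=v_\alpha$.
\end{proof}

\subsection{Radin forcing with interleaved collapses}\label{ss:radin}

Call $A\subseteq\Pt(\delta)$ \emph{open} if $(t,w)\in A$ and $t'\le t$ imply $(t',w)\in A$. An \emph{entry at $\delta$} is a triple $(t,w,A)$, where $t$ is a tag at $\delta$, $w$ is a measure sequence on $\delta$, and $A\in\cF(w)$ is open.

\begin{definition}\label{radin}
Let $w$ be a measure sequence on $\delta$.
\begin{enumerate}
\item[(a)] A condition in $\bR_w$ is a sequence $q=\langle(t_i,w_i,A_i):i\le n\rangle$ of entries at cardinals $\delta_0<\dots<\delta_n$, such that $w_n=w$ and $t_{i+1}$ starts at $\delta_i$ for $i<n$.
\item[(b)] For such a $q$, let $f_i:X_{\delta_i}\to X_\delta$ be the composition of the embeddings in $t_{i+1},\dots,t_n$, with $f_n$ the identity. The \emph{points of $q$} are $v_i=(f_{i+1}(t_{i+1}),w_i)$ for $i<n$. Thus $e_{v_i}=f_i$.
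\item[(c)] We say that $q$ \emph{refines} the entry $(t,w,A)$ if $f_0(t_0)\le t$, $v_i\in A$ for all $i<n$, and $f_i[A_i]\subseteq A$ for all $i\le n$.
\item[(d)] We put $q\le p$ if $q$ is obtained by replacing each entry of $p$ by a sequence which refines it. We write $q\le^*p$ if in addition $q$ and $p$ have the same length.
\end{enumerate}
\end{definition}

Refining an entry does not change the composite embeddings between the cardinals already present. Together with the openness of the sets $A$, this shows that $\le$ is transitive.

Given an entry $(t,w,A)$, suppose that $v\in A$, $t\in\ran(e_v)$, and $e_v^{-1}[A]\in\cF(w_v)$. Then the entry is refined by
\[
\langle(e_v^{-1}(t),w_v,e_v^{-1}[A]),\ (t_v,w,A)\rangle .
\]
We call this \emph{adding} $v$. By (M1) and (M3), the set of points which can be added is in $\cF(w)$.

\subsection{Basic properties of the forcing notion $\bR_w$}\label{ss:basic}

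Fix a measure sequence $w=(\delta,\langle U_\alpha:\alpha<\ell\rangle)$. The \emph{stem} of a condition $d\cat\langle(t,w,A)\rangle$ is $s=(d,t)$, and we write the condition as $s\cat A$. Stems belong to $X_\delta$. We write $s'\le^*s$ if $s'\cat A\le^*s\cat A$.

\begin{lemma}\label{size}
\begin{enumerate}
\item[(a)] Below a condition $\langle(t_i,w_i,A_i):i\le n\rangle$, the forcing $\bR_w$ is the product of the forcings $\bR_{w_i}/\langle(t_i,w_i,A_i)\rangle$.
\item[(b)] $\bR_w$ is a union of $\kappa_2(\delta)$ centered sets, and $|\bR_w|\le2^{\kappa_2(\delta)}<\kappa_6(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (a) restates the definition of the order. For (b), finitely many conditions with the same stem have a common extension, and $|X_\delta|=\kappa_2(\delta)$.
\end{proof}

The proof of the Prikry property follows the usual one for Radin forcing (see \cite{gitik}), with (M2) taking care of the collapses.

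\begin{lemma}\label{prikry}
Let $p=\langle(t,w,A)\rangle$, and let $\varphi$ be a statement in the forcing language of $\bR_w$. Then some $p'\le^*p$ decides $\varphi$.
\end{lemma}

\begin{proof}
Say that a stem $s$ \emph{decides} if $s\cat B$ decides $\varphi$ for some $B$. Call $s$ \emph{good} if some $s'\le^*s$ decides, and \emph{bad} otherwise. If $s=(d,t')\in\ran(e_v)$ and $B\in\cF(w_v)$ is open, define the stem
\[
s+(v,B)=\bigl(d\cat\langle(e_v^{-1}(t'),w_v,B)\rangle,\ t_v\bigr).
\]
Whether it is good does not depend on $B$, so in that context we write $s+v$.

\begin{claim}
If $s+v$ is good for $U_\alpha$-almost all $v$, then $s$ is good.
\end{claim}

\begin{proof}
Let $D(v)$ be the set of $g\in\bI(\delta_v,\delta)$ with the following property. For every $d\in\bR_{w_v}$, if the stem $(d,(\delta_v,e_v,g'))$ decides for some $g'\le g$, then $(d,(\delta_v,e_v,g))$ decides. By Lemmas \ref{dist} and \ref{size}(b), $D(v)$ is dense open. By (M2), $r_v\in D(v)$ for almost all $v$.

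So for almost all $v$ there are $s_v\le^*s$ in $\ran(e_v)$ and $B_v$ such that $s_v+(v,B_v)$ decides. By (M1) we may assume that $s_v$ is a fixed stem $s'=(d',t')$. We may also assume that the decision is always the same, say in favour of $\varphi$.

Let $B$ be the set of points $x$ such that $x\in e_v[B_v]$ for $U_\alpha$-almost all $v$. This set is open. A diagonal intersection shows that $B_v=e_v^{-1}[B]$ for almost all $v$. Let $Y$ be the set of all $v$ such that $s'\in\ran(e_v)$, $e_v^{-1}[B]\in\cF(w_v)$, and for some $A_v$ the condition
\[
p_v=(s'+(v,e_v^{-1}[B]))\cat A_v
\]
forces $\varphi$. Then $Y$ is open and $Y\in U_\alpha$. Fix $A_v$ for each $v\in Y$, and put
\begin{align*}
Y^-&=\{x\in B:e_x^{-1}[B]\in\cF(w_x)\},\\
Y^+&=\{x:\Pt(\delta_x)\setminus e_x^{-1}[Y]\notin\cF(w_x)\},\\
A^\Delta&=\{x:x\in A_v\text{ and }e_x^{-1}[A_v]\in\cF(w_x)\text{ for all }v\in Y\cap\ran(e_x)\}.
\end{align*}
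By (M3), $Y^-\in U_\beta$ for $\beta<\alpha$, and $Y^+\in U_\beta$ for $\beta>\alpha$. By (M1) and (M3), $A^\Delta\in\cF(w)$. So the open set $A'=(Y^-\cup Y\cup Y^+)\cap A^\Delta$ is in $\cF(w)$. We show that every $q\le s'\cat A'$ is compatible with some $p_v$. It follows that $s'\cat A'$ forces $\varphi$, which proves the claim.

The part of $q$ that extends $d'$ will not be changed. Let $\langle(t_i,w_i,A_i):i\le n\rangle$ be the part that refines $(t',w,A')$, with $f_i$ and $v_i$ as in Definition \ref{radin}. Let $i$ be least such that $i=n$ or $v_i\notin Y^-$.

If $i=n$ or $v_i\in Y^+$, then $f_i^{-1}[Y]$ belongs to one of the measures of $w_i$, and we can add one of its members to the $i$th entry. This leaves $v_0,\dots,v_{i-1}$ unchanged. So in all cases we may assume that $v_k\in Y^-$ for $k<i$, and that $v=v_i$ is in $Y$.

For $k\le i$, replace $A_k$ by $A_k\cap f_k^{-1}[B]$. This set is in $\cF(w_k)$, by the definitions of $Y^-$ and $Y$. For $i<k<n$ we have $v\in\ran(f_k)$ and $v_k\in A^\Delta$. Hence $v_k\in A_v$ and $f_k^{-1}[A_v]\in\cF(w_k)$. For all $k>i$, replace $A_k$ by $A_k\cap f_k^{-1}[A_v]$.

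Now the entries up to $i$ refine $(e_v^{-1}(t'),w_v,e_v^{-1}[B])$, and the later entries refine $(t_v,w,A_v)$. So we have found a common extension of $q$ and $p_v$.
\end{proof}

Suppose that the stem of $p$ is bad. Let $A^*$ be the set of $v\in A$ such that $s+v$ is bad for every bad $s\in\ran(e_v)$. This set is open, and it is in $\cF(w)$ by the claim and (M1).

Let $q=\langle(t_i,w_i,A_i):i\le n\rangle$ refine $(t,w,A^*)$, and put $s_i=(q\rest i,f_i(t_i))$. The stem $s_0$ is bad, and $s_{i+1}=s_i+(v_i,A_i)$ with $v_i\in A^*$. By induction the stem $s_n$ of $q$ is bad. So no extension of $\langle(t,w,A^*)\rangle$ decides $\varphi$, which is impossible.
\end{proof}

\begin{lemma}\label{nosubsets}
If the first tag of $p\in\bR_w$ starts at $\delta'$, then $\bR_w/p$ adds no bounded subsets of $\kappa_6(\delta')$.
\end{lemma}

\begin{proof}
Let $\dot x$ name a subset of $\nu<\kappa_6(\delta')$. We show by induction on the length of $p$ that some extension of $p$ decides $\dot x$. This suffices, as the hypothesis passes to extensions of $p$.

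Suppose that $p=\langle((\delta',e,h),w,A)\rangle$. For $\zeta<\nu$, consider the set of $g\le h$ such that $\langle((\delta',e,g),w,B)\rangle$ decides ``$\zeta\in\dot x$'' for some $B\subseteq A$. By Lemma \ref{prikry}, it is dense open below $h$. By Lemma \ref{dist}, some $g$ lies in all these sets. Since $\nu<\delta$, we can intersect the corresponding sets $B$.

If $p$ is longer, write the forcing as $\bR'\times\bR''$, where $\bR''$ is the forcing below the last entry. Let the tag of that entry start at $\delta''$. Then $|\bR'\times\nu|<\kappa_6(\delta'')$. By the first case, some condition in $\bR''$ decides the set of $(q,\zeta)\in\bR'\times\nu$ such that $q$ forces $\zeta\in\dot x$. This reduces $\dot x$ to an $\bR'$-name, and the induction hypothesis applies.
\end{proof}

\subsection{The final model}\label{ss:final}

Let $u$ and $t^*$ be given by Lemma \ref{exist}. Let $K$ be $\bR_u$-generic over $V[G]$, containing a condition whose first tag starts at $\omega$, and put
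\[
W=V[G][K].
\]
Let $C$ be the set of $\delta<\Omega$ at which some member of $K$ has an entry. For $\delta\in C$, let $w^\delta$ be the measure sequence in that entry. Let $K\rest\delta$ be the $\bR_{w^\delta}$-generic filter given by Lemma \ref{size}(a).

\begin{lemma}\label{generic}
\begin{enumerate}
\item[(a)] $C$ is closed and unbounded in $\Omega$.
\item[(b)] An ordinal $\delta\in C$ is a limit point of $C$ iff $w^\delta$ has positive length. In that case $\kappa_2(\delta)$ has cardinality at most $\delta$ in $W$.
\item[(c)] For $\delta\in C$, every subset of $\delta$ in $W$ belongs to $V[G][K\rest\delta]$.
\item[(d)] $\Omega$ is inaccessible in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a condition has an entry at $\delta$ whose tag starts at $\delta'$, and that $\delta'<\gamma<\delta$. Shrinking its set to the points $v$ with $\delta_v>\gamma$ forces $C\cap(\delta',\gamma]=\emptyset$. So $C$ is closed. If $w^\delta$ has length $0$, then by density some condition in $K$ has the empty set in its entry at $\delta$. So $\delta$ is not a limit point of $C$.

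Suppose that $w^\delta$ has positive length. For $\delta'\in C\cap\delta$, all conditions in $K$ with entries at $\delta'$ and $\delta$ give the same composite embedding $X_{\delta'}\to X_\delta$. By (M1) and density, the ranges of these embeddings cover $X_\delta$. So $C\cap\delta$ is unbounded in $\delta$, and $X_\delta$ is a union of at most $\delta$ sets of size less than $\delta$. The same argument shows that $C$ is unbounded in $\Omega$. This proves (a) and (b).

For (c), factor the forcing at $\delta$. The lower factor has size less than $\kappa_6(\delta)$. By Lemma \ref{nosubsets}, the upper factor adds no new nice names, in the lower factor, for subsets of $\delta$.

For (d), it follows from (c) that $\Omega$ is a strong limit cardinal. For regularity we use the repeat point argument (see \cite{gitik}). Let $A^*$ be the intersection of the sets $j(A)$ for open $A\in\cF(u)$. Then $A^*\in M$, and $(t^*,j(u),A^*)$ is an entry in $M$. By Lemma \ref{exist}, every $q\in\bR_u$ satisfies
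\[
q\cat\langle(t^*,j(u),A^*)\rangle\le j(q).
\]
Let $K^*$ be generic over $W$ for $j(\bR_u)/\langle(t^*,j(u),A^*)\rangle$. By Lemma \ref{size}(a), $K\times K^*$ generates a $j(\bR_u)$-generic filter over $M$, and this filter contains $j[K]$. So $j$ lifts to an elementary embedding of $W$ with critical point $\Omega$. Hence $\Omega$ is regular in $W$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}\label{ss:complete}

Clause (a) is Lemma \ref{generic}(d). Let $\delta_0$ be either $\omega$ or a limit point of $C$ below $\Omega$. Let $\delta_1<\delta_2<\cdots$ be the next $\omega$ members of $C$, with supremum $\delta_\omega$. The intervals $[\delta_0,\delta_\omega)$ of this form cover $[\omega,\Omega)$, so it suffices to prove (b) and (c) in each of them.

Fix $n>0$. By Lemma \ref{generic}(b), the measure sequences at $\delta_1,\dots,\delta_n$ have length $0$. So some condition in $K$ has entries with empty sets at all these cardinals, and also has an entry at $\delta_0$ if $\delta_0>\omega$. By Lemma \ref{size}(a),
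\[
V[G][K\rest\delta_n]=V^n[K\rest\delta_0],
\]
where $V^n$ is a generic extension of $V[G]$ by $\prod_{k<n}\bI(\delta_k,\delta_{k+1})$. If $\delta_0=\omega$, the filter $K\rest\delta_0$ is absent. By Lemma \ref{generic}(c), this model contains all subsets of $\delta_n$ in $W$. Lemma \ref{local} applies to $V^n$, and $n$ can be taken as large as we like.

Suppose first that $\delta_0=\omega$. The Levy collapse in $\bB(\omega)$ makes $\kappa_1(\omega)=\aleph_1$. By Lemma \ref{local}, the uncountable cardinals of $W$ below $\delta_\omega$ are exactly the $\kappa_i(\delta_k)$, for $1\le i\le8$ and $k<\omega$. Each of them satisfies $\MP(\mu)$ and $2^{<\mu}\le\mu^{++}$.

Suppose now that $\delta_0$ is a limit point of $C$. Let $\mu=\kappa_i(\delta_k)$ be at least $\kappa_3(\delta_0)$, and take $n>k+1$. In $V^n$ we have $\MP(\mu)$, and $\mu=\nu^+$ for some $\nu\ge\kappa_2(\delta_0)$ with $2^\nu\le\mu^{++}$. The filter $K\rest\delta_0$ is generic over $V^n$ for a union of $\kappa_2(\delta_0)$ centered sets. So it preserves all cardinals from $\kappa_3(\delta_0)$ on, and by Lemma \ref{centered} it preserves $\MP(\mu)$. The forcing is $\nu^+$-c.c.\ and has size at most $2^\nu$, so it also preserves $2^{<\mu}\le\mu^{++}$.

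The ordinal $\delta_0$ is a limit of cardinals of $W$. By Lemma \ref{generic}(b), its successor in $W$ is $\kappa_3(\delta_0)$. Hence the cardinals $\mu$ just considered are all the successor cardinals of $W$ in $(\delta_0,\delta_\omega)$.

This proves (b), and shows that $2^\nu\le\nu^{+3}$ for all infinite $\nu<\Omega$. As noted in the introduction, $\MP(\nu^+)$ implies $2^\nu\ge\nu^{+3}$. So (c) holds.

Finally, let $\Omega'\le\Omega$ be the least inaccessible cardinal of $W$. By (c), all limit cardinals below $\Omega'$ are strong limit cardinals. So every uncountable regular cardinal below $\Omega'$ is a successor cardinal. Thus $W_{\Omega'}$ is a model of ZFC in which $\MP(\mu)$ holds for every uncountable regular $\mu$. \qed

\end{document}
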